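\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\ZZ{{\mathbb Z}}
\def\KK{{\mathcal K}}
\def\BH{{\mathcal B(H)}}
\def\xx{{\mathbf x}}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{The unitary Karoubi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U(A)$ be the unitary group of a real or complex stable $C^*$-algebra $A$. We prove that the integral homology of $U(A)$, taken as a discrete group, is the homology of its topological classifying space. This is the counterpart, for positive definite forms, of the theorem of Suslin and Wodzicki on Karoubi's conjecture. In particular, the abstract group of unitary operators $1+k$, with $k$ compact, has the homology of $BU$. We obtain the same comparison for the unitary group of the Calkin algebra and for the stable unitary group of every properly infinite $C^*$-algebra.
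\end{abstract}
\maketitle

\section{Introduction}

For a topological group $G$, write $G^\delta$ for the underlying discrete group. In \cite{Milnor}, J.~Milnor studied the natural map
$$\eta: BG^\delta\longrightarrow BG$$
and conjectured that, for Lie groups, it induces an isomorphism on homology with finite coefficients. With integer coefficients this is false already for $G=U(n)$: the group $H_1(U(n)^\delta,\ZZ)$ is uncountable, and the rational Chern classes of flat bundles vanish.

Groups of operators behave differently. Let $H$ be a separable infinite-dimensional Hilbert space. The unitary group $U(H)$ is contractible by Kuiper's theorem \cite{Kuiper}, and P.~de la Harpe and D.~McDuff proved that $U(H)^\delta$ is acyclic \cite{HM}. So in this case $\eta$ is an isomorphism on integral homology. Now let $\KK$ be the algebra of compact operators on $H$, and call a $C^*$-algebra $A$ stable if $A\cong A\otimes\KK$. M.~Karoubi conjectured \cite{Karoubi} that the algebraic and topological $K$-theories of a stable algebra coincide. In positive degrees this says that $\eta$ is an integral homology isomorphism for $GL_\infty(A)$. The conjecture was proved by A.~Suslin and M.~Wodzicki \cite{SW}, building on work of N.~Higson \cite{Higson}. It was extended to properly infinite algebras in \cite{CP}, and to Hermitian $K$-theory, that is, to the groups of hyperbolic forms, in \cite{KW}.

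This leaves out the group of a positive definite form,
$$U(A)=\{\,1+a \ \text{unitary}\mid a\in A\,\},$$
whose basic example is the normal subgroup $U(\KK)$ of $U(H)$. We give it the norm topology.

\vspace{.3cm}\noindent{\bf Problem.} Let $A$ be stable. Does $\eta$ induce an isomorphism $H_*(U(A)^\delta,\ZZ)\cong H_*(BU(A),\ZZ)$?

\vspace{.3cm}\noindent In degree one the answer is positive, since the identity component of $U(A)$ is perfect \cite{HS}. We know of no answer in the literature in higher degrees, even for $A=\KK$. The proof in \cite{SW} goes through excision, which is deduced there from the homology of groups of triangular matrices. The group $U(A)$ has no nontrivial unipotent elements, so that argument is not available.

We solve the problem in all degrees. Algebras may be real or complex, and homology has integer coefficients.

\vspace{.4cm}\noindent{\bf Theorem 1.} For every stable $C^*$-algebra $A$, the map $BU(A)^\delta\to BU(A)$ is a homology isomorphism.

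\vspace{.4cm}\noindent A unital $C^*$-algebra is properly infinite if it contains two isometries with orthogonal ranges. The Cuntz algebras are examples. Put $U_n(A)=U(M_n(A))$.

\vspace{.4cm}\noindent{\bf Theorem 2.} For every unital properly infinite $C^*$-algebra $A$, the map
$$\varinjlim H_*(U_n(A)^\delta)\longrightarrow \varinjlim H_*(BU_n(A))$$
is an isomorphism.

\vspace{.4cm}\noindent{\bf Corollary.} The discrete group $U(\KK)$ has the homology of $BU$. Thus its cohomology ring is $\ZZ[c_1,c_2,\dots]$ and its Schur multiplier is $\ZZ$. Its real and quaternionic analogues have the homology of $BO$ and $BSp$. The map $\eta$ is also a homology isomorphism for the unitary group of the complex Calkin algebra $\BH/\KK$.

\vspace{.4cm}\noindent The proofs use infinite direct sums, and they give no information on Milnor's conjecture for finite-dimensional groups.

The paper goes as follows. Section 2 collects facts about the multiplier algebra $M(A)$. The main step is Proposition \ref{prop_main} in Section 3: every isometry of $M(A)$ acts trivially on $H_*(U(A)^\delta)$. Homological stability is usually proved with a complex of orthogonal frames. Here the vectors of one $U(A)$-orbit are all congruent modulo $A$, so no two of them are orthogonal. We use instead a complex of affine simplices whose consecutive edges are compact and of rapidly increasing size. Its quotient by $U(A)$ is contracted by adding a vertex that has the same inner product with all vertices of a given simplex. This device comes from C.-H.~Sah's work on compact classical groups \cite{Sah}. In Section 4 we pass to the Bousfield--Kan completion, where Proposition \ref{prop_main} yields split exactness and then homotopy invariance. The last implication is Higson's theorem \cite{Higson}, and we include a short proof in the form that we need. The theorems and the corollary are deduced in Section 5.

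\section{Technical results about multipliers}

Let $A\cong A'\otimes\KK$ be a nonzero stable algebra and $M=M(A)$. We write $x\equiv y$ if $x-y\in A$, and we view $U(A)$ as the group of unitaries $g\in M$ with $g\equiv1$. An isometry $s\in M$ defines an endomorphism $\Ad_s(a)=sas^*$ of $A$. We use the same name for the induced endomorphism $1+a\mapsto 1+sas^*$ of $U(A)$.

The algebra $M$ contains $\BH$. Fix isometries $s_0,s_1,\ldots\in\BH$ with orthogonal ranges and $\sum s_ns_n^*=1$. This sum converges strictly in $M$, so
\begin{equation}\label{eq_tail}
\|s_n^*a\|\to0\qquad\text{for all } a\in A.
\end{equation}
If $w,z\in M$ are isometries with $w^*z=0$, then
$$\tau(w,z)=1-ww^*-zz^*+wz^*+zw^*$$
is a self-adjoint unitary that interchanges $w$ and $z$.

\begin{lemma}\label{lem_monoid}
Let the monoid of isometries of $M$ act on a set, with $s$ acting by a map $\theta(s)$. Suppose that $\theta(t)$ is surjective for some isometry $t\in\BH$ with infinite-dimensional cokernel. Then the action is trivial.
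\end{lemma}

\begin{proof}
Each $s_i$ equals $u_it$ for a unitary $u_i\in\BH$, so $\theta(s_i)$ is surjective. Let $s\in M$ be an isometry and put $\tau=\tau(s_0s,s_1)$. Since $\tau s_2=s_2$, the map $\theta(\tau)$ is the identity. Since $\tau s_0s=s_1$, we get
$$\theta(s_0)\theta(s)=\theta(s_1).$$
The cases $s=1$ and $s=s_0$ show that $\theta(s_0)=\theta(s_1)$ is idempotent. A surjective idempotent is the identity. Hence $\theta(s)$ is the identity as well.
\end{proof}

A positive element $h\in A$ is strictly positive if $hA$ is dense in $A$. Such elements exist when $A$ is separable. They can be cancelled: if $x\in M$ and $xh=0$ or $hx=0$, then $x=0$.

\begin{lemma}\label{lem_factor}
Let $A$ be separable, $S\subset A$ finite and $\varepsilon>0$. There is a strictly positive $h\in A$ such that every $a\in S$ can be written as $a=bh=hch$, where $b,c\in A$ have norm less than $\varepsilon$.
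\end{lemma}

\begin{proof}
We use a standard factorization. If $x^*x\leq d$ in $A$, then $\|xf(d)\|\leq\|d^{1/2}f(d)\|$ for every continuous real function $f$. Therefore the sequence $x(d+1/n)^{-1/4}$ converges to some $y\in A$, and $x=yd^{1/4}$.

Taking $d=a^*a$, write each $a\in S$ as a product $a'a''$ in $A$. Now let $d$ be the sum of a strictly positive element and of all the elements $a'a'^*$ and $a''^*a''$. Then $h=d^{1/4}$ is strictly positive, $a'\in hA$ and $a''\in Ah$. So $S\subset hAh$. To obtain the norm bounds, multiply $h$ by a large number.
\end{proof}

We call a row $\xx=(x_0,\dots,x_p)$ of elements of $M$ a {\it frame} if $x_i\equiv s_{n_i}$ for distinct indices $n_i$ and the Gram matrix $\xx^*\xx$ is invertible. A subrow of a frame is a frame. Invertibility of the Gram matrix is preserved when $\xx$ is multiplied on the right by an invertible matrix. For a frame put
$$q(\xx)=1-\xx(\xx^*\xx)^{-1}\xx^*.$$
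The empty row is a frame, with $q=1$. The element $q=q(\xx)$ is a projection. For $y\in M$, the equality $qy=y$ means that $\xx^*y=0$, and $qy=0$ means that $y=\xx c$ for a column $c$ over $M$. The stabilizer of $\xx$ in $U(A)$ is $U(qAq)$. If $x\equiv s_n$ is a frame of length one, then $\hat x=x(x^*x)^{-1/2}$ is an isometry and $\hat x\equiv s_n$.

\begin{lemma}\label{lem_frames}
Let $\xx$ be a frame and $q=q(\xx)$.
\begin{enumerate}
\item For all large $n$ there are isometries $z_n\equiv s_n$ with $qz_n=z_n$ and $\|z_n-s_n\|\to0$.
\item There is an isometry $s\in M$ with $ss^*=q$. Hence $U(qAq)=\Ad_s(U(A))$.
\item Let $w\equiv w'\equiv s_n$ be isometries with $qw=w$ and $qw'=w'$, where $n$ is not an index of $\xx$. Then $w'=gw$ for some $g\in U(qAq)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For large $n$ the column $\xx^*s_n$ has entries in $A$, and it tends to zero by \eqref{eq_tail}. So $qs_n\equiv s_n$ and $\|qs_n-s_n\|\to0$. Take $z_n=\widehat{qs_n}$.

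(2) Let $z$ be one of the $z_n$ and put $e=q-zz^*$. The strictly convergent sum
$$t=\sum_{m\geq0}\big(s_{m+1}es_m^*+s_m(1-e)s_m^*\big)$$
is an isometry with $tt^*=1-s_0es_0^*$. Then $s=zt^*+es_0^*$ satisfies $s^*s=1$ and $ss^*=zz^*+e=q$.

(3) The rows $(\xx,w)$ and $(\xx,w')$ are frames. Apply (1) to both of them, with the same large index. We get isometries $z\equiv z'$, as close in norm as we wish, with
$$qz=z,\qquad qz'=z',\qquad w^*z=w'^*z'=0.$$
The element
$$r_0=z'z^*+(1-z'z'^*)(1-zz^*)$$
lies in $1+qAq$ and is close to $1$, so it is invertible. It satisfies $r_0z=z'$ and $r_0^*z'=z$. Hence its unitary part $r=r_0(r_0^*r_0)^{-1/2}$ lies in $U(qAq)$ and takes $z$ to $z'$. Put
$$g=\tau(w',z')\,r\,\tau(w,z).$$
Then $gw=w'$ and $g-1\in qMq$. Finally $g\equiv\tau(w,z)^2=1$.
\end{proof}

\section{A complex with an action of $U(A)$}

Let $A$ be separable and stable, and put $G=U(A)^\delta$. We define a semi-simplicial set $X$. Its vertices are the triples $(v,n,h)$ in which $v\equiv s_0$, the element $v^*v$ is invertible, $n\geq1$ is an integer and $h\in A$ is strictly positive. A $p$-simplex is a sequence of vertices $\sigma=(v_i,n_i,h_i)_{0\leq i\leq p}$ such that
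\begin{enumerate}
\item[(a)] $n_{i-1}<n_i$ and $h_{i-1}\in Ah_i$ for $1\leq i\leq p$;
\item[(b)] $v_i-v_{i-1}=x_ih_i$ with $x_i\equiv s_{n_i}$ for $1\leq i\leq p$;
\item[(c)] the row $\xx_\sigma=(v_0,x_1,\dots,x_p)$ is a frame.
\end{enumerate}
By cancellation, the $x_i$ are determined by $\sigma$. We write $q_\sigma=q(\xx_\sigma)$.

The face maps delete a vertex. Let us check that they preserve (a)--(c). This is clear for the last vertex. If $v_0$ is deleted, the new row is $(v_0+x_1h_1,x_2,\dots,x_p)$. If $v_i$ is deleted, where $0<i<p$, write $h_i=ah_{i+1}$ with $a\in A$. Then
$$v_{i+1}-v_{i-1}=(x_{i+1}+x_ia)h_{i+1}.$$
In both cases the new row is obtained from $\xx_\sigma$ by an elementary column operation with coefficient in $A$, followed by the deletion of an entry. So it is a frame with the required indices.

The group $G$ acts on $X$ by $g(v,n,h)=(gv,n,h)$, and $\xx_{g\sigma}=g\xx_\sigma$. The stabilizer of a simplex is therefore
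$$G_\sigma=U(q_\sigma Aq_\sigma).$$

\begin{lemma}\label{lem_X}
The complex $X$ is acyclic.
\end{lemma}

\begin{proof}
It suffices to find, for any finite set of simplices, one vertex that can be appended to each of them. Let $\varepsilon>0$. By Lemma \ref{lem_factor}, there is a strictly positive $h$ such that
$$h_i\in Ah,\qquad s_0-v_i=k_ih,\qquad k_i\in A,\quad \|k_i\|<\varepsilon$$
for all vertices $(v_i,n_i,h_i)$ involved. For $n$ greater than all the $n_i$ put $v=s_0+s_nh$. Then $v^*v=1+h^2$, so $(v,n,h)$ is a vertex.

If $\sigma$ is one of our simplices, with last vector $v_p$, then $v-v_p=(s_n+k_p)h$. By \eqref{eq_tail}, the Gram matrix of $(\xx_\sigma,s_n+k_p)$ is close to $\xx_\sigma^*\xx_\sigma\oplus1$ when $\varepsilon$ is small and $n$ is large. For such $\varepsilon$ and $n$ it is invertible, and $(v,n,h)$ can be appended to $\sigma$.
\end{proof}

\begin{lemma}\label{lem_quot}
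The quotient $X/G$ is acyclic.
\end{lemma}

\begin{proof}
Let $S$ be a finite set of simplices closed under taking faces. We include the empty simplex, with stabilizer $G$. For nonempty $\sigma\in S$ put
$$u_\sigma=\xx_\sigma(\xx_\sigma^*\xx_\sigma)^{-1}(1,0,\dots,0)^T.$$
Then $u_\sigma\equiv s_0$ and $q_\sigma u_\sigma=0$. Moreover, $v_0^*u_\sigma=1$ and $x_i^*u_\sigma=0$, so that $v_i^*u_\sigma=1$ for all $i$. By Lemma \ref{lem_factor} we can choose a strictly positive $h$ such that, for all nonempty $\sigma\in S$,
\begin{equation}\label{eq_choice}
h_p\in Ah,\qquad v_p-u_\sigma=k_\sigma h,\qquad u_\sigma^*u_\sigma-1=ha_\sigma h,
\end{equation}
where $p=\dim\sigma$, $k_\sigma,a_\sigma\in A$ and $\|a_\sigma\|<1$. By cancellation, $a_\sigma$ is self-adjoint and $q_\sigma k_\sigma=0$. Choose $n$ greater than all the indices occurring in $S$, and so large that Lemma \ref{lem_frames}(1) provides $z_n$ for every $\xx_\sigma$ with $\sigma\in S$.

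For an arbitrary simplex $\sigma$, let $Z(\sigma)$ be the set of all $v$ such that $(\sigma,(v,n,h))$ is a simplex and
$$v^*v=1+h^2,\qquad v_i^*v=1\quad\text{for all vectors $v_i$ of $\sigma$}.$$
Clearly $Z(g\sigma)=gZ(\sigma)$, and $Z(\sigma)\subseteq Z(\sigma')$ if $\sigma'$ is a face of $\sigma$. We claim that, for $\sigma\in S$, the set $Z(\sigma)$ is exactly one $G_\sigma$-orbit.

The set $Z(\varnothing)$ consists of the elements $w(1+h^2)^{1/2}$ with $w\equiv s_0$ an isometry. It is one $G$-orbit by Lemma \ref{lem_frames}(3), applied to the empty frame. Let $\sigma\neq\varnothing$ and put $b=(1-a_\sigma)^{1/2}$. This element is invertible and $b\equiv1$. By Lemma \ref{lem_frames}(1) and (3), the claim will follow from the equality
\begin{equation}\label{eq_Z}
Z(\sigma)=\{\,u_\sigma+wbh\mid w\equiv s_n \text{ an isometry},\ q_\sigma w=w\,\}.
\end{equation}

Let $v=u_\sigma+wbh$ belong to the right-hand side. The isometry $w$ is orthogonal to $u_\sigma$ and to all the $v_i$. Therefore $v_i^*v=1$ and
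$$v^*v=u_\sigma^*u_\sigma+h(1-a_\sigma)h=1+h^2.$$
Also $v\equiv s_0$ and $v-v_p=(wb-k_\sigma)h$, where $wb-k_\sigma\equiv s_n$. Since $q_\sigma k_\sigma=0$, the row $(\xx_\sigma,wb-k_\sigma)$ is the product of the frame $(\xx_\sigma,w)$ and an invertible triangular matrix. Hence $v\in Z(\sigma)$.

Conversely, let $v\in Z(\sigma)$. By (b) and \eqref{eq_choice}, we have $v-u_\sigma=yh$ with $y\equiv s_n$. For all $i$ we have $v_i^*(v-u_\sigma)=0$. Thus $v_0^*yh=0$ and $h_ix_i^*yh=0$, and cancellation gives $q_\sigma y=y$. In particular $u_\sigma^*y=0$, so
$$hy^*yh=v^*v-u_\sigma^*u_\sigma=hb^2h.$$
Hence $y^*y=b^2$, and $w=yb^{-1}$ is an isometry of the required kind. This proves \eqref{eq_Z} and the claim.

By the claim, the formula
$$c[\sigma]=[\sigma,(v,n,h)],\qquad v\in Z(\sigma),$$
is well defined on the orbits $[\sigma]$ of the simplices in $S$. For $\dim\sigma=p$ we have $d_ic[\sigma]=c[d_i\sigma]$ when $i\leq p$, and $d_{p+1}c[\sigma]=[\sigma]$. So every cycle of the augmented chain complex of $X/G$ that is supported on these orbits is a boundary. Every cycle is supported in this way for some $S$.
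\end{proof}

\begin{prop}\label{prop_main}
Let $A$ be any stable $C^*$-algebra and $s\in M(A)$ an isometry. Then $\Ad_s$ induces the identity on $H_*(U(A)^\delta)$.
\end{prop}

\begin{proof}
Assume first that $A$ is separable. We use induction on the degree $k$, the case $k=0$ being trivial. Since $X$ is acyclic, there is a spectral sequence
$$E^1_{i,j}=H_j(G,C_i(X))=\bigoplus_{[\sigma]\in X_i/G}H_j(G_\sigma)\ \Longrightarrow\ H_{i+j}(G).$$
Let $j<k$. By Lemma \ref{lem_frames}(2) and the induction hypothesis, each inclusion $G_\sigma\subset G$ induces an isomorphism on $H_j$. Hence the projection $C_*(X)\to C_*(X/G)$ identifies the $j$-th row of $E^1$ with the complex $C_*(X/G)\otimes H_j(G)$. By Lemma \ref{lem_quot},
$$E^2_{i,j}=0\qquad\text{for } i>0,\ j<k.$$
It follows that $H_k(G)$ is generated by the images of the homology groups of the vertex stabilizers.

The stabilizer of a vertex $(v,n,h)$ is the stabilizer of the isometry $\hat v\equiv s_0$. By Lemma \ref{lem_frames}(3), it is conjugate in $G$ to the stabilizer of $s_0$. The latter equals $\Ad_t(G)$, where $t\in\BH$ is an isometry with $tt^*=1-s_0s_0^*$. So $\Ad_t$ is surjective on $H_k(G)$, and Lemma \ref{lem_monoid} completes the induction.

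Now let $A=A'\otimes\KK$ be arbitrary. A given cycle involves finitely many elements of $A$. Enlarging countably many times, we find a separable subalgebra $A_0=A_0'\otimes\KK$ that contains them and is preserved by left and right multiplication by $s$ and $s^*$. Then $s$ defines an isometry of $M(A_0)$, and the separable case applies.
\end{proof}

\section{Completion of $BU(A)^\delta$}

We need two properties of the Bousfield--Kan completion $\ZZ_\infty$, which is a functor from pointed connected spaces to pointed connected spaces.
\begin{enumerate}
\item[(BK1)] A map $f$ is a homology isomorphism if and only if $\ZZ_\infty f$ is a weak equivalence \cite[I.5.5]{BK}.
\item[(BK2)] The functor $\ZZ_\infty$ preserves a fibre sequence of connected spaces if the fundamental group of the base acts trivially on the homology of the fibre \cite[II.5.1]{BK}.
\end{enumerate}
Fix $n\geq1$. For any $C^*$-algebra $E$ put
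$$F(E)=\pi_n\big(\ZZ_\infty BU(E)^\delta\big).$$
We write this group multiplicatively.

\begin{lemma}\label{lem_F}
Let $A$ be stable.
\begin{enumerate}
\item For every isometry $s\in M(A)$, the map $F(\Ad_s)$ is the identity.
\item For every split extension of $C^*$-algebras $0\to A\to D\to E\to0$, the group $F(A)$ maps isomorphically onto the kernel of $F(D)\to F(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{prop_main} and (BK1), each $F(\Ad_s)$ is bijective. Apply Lemma \ref{lem_monoid}.

(2) The sequence $1\to U(A)\to U(D)\to U(E)\to1$ is split exact. The group $U(D)$ acts on $U(A)$ through conjugation by unitaries of $M(A)$. By Proposition \ref{prop_main}, it acts trivially on homology. So (BK2) gives a fibre sequence of completions. This sequence has a section, and its boundary maps vanish.
\end{proof}

The next statement is Higson's homotopy invariance theorem \cite{Higson} for the functor $F$, and we claim no novelty for the implication from Lemma \ref{lem_F}. The bracket in the proof is Cuntz's pairing with quasihomomorphisms \cite{Cuntz}. The argument applies to real scalars and does not require $F$ to be abelian.

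\begin{prop}\label{prop_homotopy}
Let $A$ be stable and let $\varphi_t:E\to A$, $0\leq t\leq1$, be a pointwise continuous family of $*$-homomorphisms. Then $F(\varphi_0)=F(\varphi_1)$.
\end{prop}

\begin{proof}
Fix $\xi\in F(E)$. Let $\alpha,\beta:E\to M(A)$ be $*$-homomorphisms that agree modulo $A$. The algebra
$$D_\alpha=\{(e,y)\in E\oplus M(A)\mid y\equiv\alpha(e)\}$$
is an extension of $E$ by $A$. It has two sections, $\tilde\alpha(e)=(e,\alpha(e))$ and $\tilde\beta(e)=(e,\beta(e))$. Using Lemma \ref{lem_F}(2), define
$$[\alpha,\beta]=\tilde\alpha_*(\xi)\,\tilde\beta_*(\xi)^{-1}\in F(A).$$
This bracket has three properties.
\begin{enumerate}
\item[(i)] $[\alpha,\gamma]=[\alpha,\beta][\beta,\gamma]$.
\item[(ii)] If $\alpha$ and $\beta$ take values in $A$, then $[\alpha,\beta]=\alpha_*(\xi)\beta_*(\xi)^{-1}$.
\item[(iii)] If $s$ is an isometry and $\gamma:E\to M(A)$ is a $*$-homomorphism with $s^*\gamma(E)=0$, then $[s\alpha s^*+\gamma,\ s\beta s^*+\gamma]=[\alpha,\beta]$.
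\end{enumerate}
Property (i) is immediate. In (ii) we have $D_\alpha=E\oplus A$, and we project to $A$. For (iii), consider the homomorphism
$$D_\alpha\to D_{s\alpha s^*+\gamma},\qquad (e,y)\mapsto(e,\,sys^*+\gamma(e)).$$
It respects both sections and restricts to $\Ad_s$ on $A$, so Lemma \ref{lem_F}(1) applies.

Reindex the isometries $s_0,s_1,\dots$ by the dyadic intervals $I\subseteq[0,1]$ of all lengths $2^{-j}$, $j\geq0$. Let $l(I)$, $m(I)$ and $r(I)$ be the left endpoint, midpoint and right endpoint of $I$. For $f\in\{l,m,r\}$ define a $*$-homomorphism $\Phi_f:E\to M(A)$ by the strictly convergent sum
$$\Phi_f(e)=\sum_I s_I\,\varphi_{f(I)}(e)\,s_I^*.$$
Only finitely many $I$ are longer than a given positive number, and $t\mapsto\varphi_t(e)$ is uniformly continuous. So the differences of these three sums converge in norm, and $\Phi_l,\Phi_m,\Phi_r$ agree modulo $A$.

Let $I_-$ and $I_+$ be the left and right halves of $I$. The isometries
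$$s=s_{[0,1]},\qquad t_+=\sum_I s_{I_+}s_I^*,\qquad t_-=\sum_I s_{I_-}s_I^*$$
have orthogonal ranges, and
\begin{align*}
\Phi_r&=s\varphi_1s^*+t_+\Phi_r\,t_+^*+t_-\Phi_m\,t_-^*,\\
\Phi_l&=s\varphi_0s^*+t_+\Phi_m\,t_+^*+t_-\Phi_l\,t_-^*.
\end{align*}
Pass from the first line to the second by changing one summand at a time. Properties (i) and (iii) give
$$[\Phi_r,\Phi_l]=[\varphi_1,\varphi_0]\,[\Phi_r,\Phi_m]\,[\Phi_m,\Phi_l]=[\varphi_1,\varphi_0]\,[\Phi_r,\Phi_l].$$
Hence $[\varphi_1,\varphi_0]=1$, and (ii) finishes the proof.
\end{proof}

\section{Proof of Theorems 1 and 2}

Let $A$ be stable. For each $p$ the algebra $A_p=C(\Delta^p,A)$ is stable, and the inclusion of constants $A\to A_p$ is a homotopy equivalence of $C^*$-algebras. By Proposition \ref{prop_homotopy}, applied for all $n$, the map
$$\ZZ_\infty BU(A)^\delta\to\ZZ_\infty BU(A_p)^\delta$$
is a weak equivalence. By (BK1), the map $BU(A)^\delta\to BU(A_p)^\delta$ is a homology isomorphism. A levelwise homology isomorphism of bisimplicial sets induces one on realizations. Therefore
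$$BU(A)^\delta\longrightarrow \big|\,[p]\mapsto BU(A_p)^\delta\,\big|$$
is a homology isomorphism. The simplicial group $U(A_p)=C(\Delta^p,U(A))$ is the singular complex of $U(A)$. So the target is weakly equivalent to $BU(A)$, and the displayed map is $\eta$. Theorem 1 is proved.

For Theorem 2 we use a retraction, as in \cite{CP}. Let $A$ be unital and properly infinite. It contains an infinite sequence of isometries $t_1,t_2,\dots$ with orthogonal ranges. They define a $*$-homomorphism
$$A\otimes\KK\to A,\qquad a\otimes e_{ij}\mapsto t_iat_j^*.$$
Consider the continuous homomorphisms
\begin{equation}\label{eq_retract}
U_n(A)\longrightarrow U(A\otimes\KK)\longrightarrow U_1(A)\subset U_n(A).
\end{equation}
Their composition is $\Ad_T$, where $T\in M_n(A)$ is the isometry whose first row is $(t_1,\dots,t_n)$ and whose other rows are zero. Inside $U_{2n}(A)$, the map $\Ad_T$ is conjugation by the unitary
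$$\begin{pmatrix}T&1-TT^*\\0&T^*\end{pmatrix}.$$
Inner automorphisms act trivially on the homology of classifying spaces, for discrete and topological groups alike. So, in the limit over $n$, the maps \eqref{eq_retract} exhibit the comparison map of Theorem 2 as a retract of the comparison map for $U(A\otimes\KK)$. The latter is an isomorphism by Theorem 1, and Theorem 2 follows.

It remains to prove the Corollary. By Palais's theorem \cite{Palais}, the inclusion $\bigcup_nU(n)\subset U(\KK)$ is a weak equivalence, and the same holds over the reals and the quaternions. The statements about $BU$, $BO$ and $BSp$ now follow from Theorem 1, applied to $\KK_{\mathbb C}$, $\KK_{\mathbb R}$ and $\mathbb H\otimes\KK_{\mathbb R}$.

Let $\mathcal Q=\BH/\KK$, and let $U(\mathcal Q)_0$ be the identity component of its unitary group. There is an extension of topological groups
$$1\to U(\KK)\to U(H)\to U(\mathcal Q)_0\to1,$$
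which is a principal bundle. It gives two fibre sequences of classifying spaces, one for the discrete topology and one for the norm topology. Property (BK2) applies to the first by Proposition \ref{prop_main}, and to the second because its base is simply connected. The total spaces are acyclic by \cite{HM} and \cite{Kuiper}, and on the fibres $\eta$ is a homology isomorphism by Theorem 1. Comparing the homotopy sequences of the completions and using (BK1), we find that $\eta$ is a homology isomorphism for $U(\mathcal Q)_0$. Finally, $U(\mathcal Q)/U(\mathcal Q)_0=\ZZ$ is discrete. The Serre spectral sequences over $B\ZZ$ then give the assertion for $U(\mathcal Q)$. \qed

\begin{thebibliography}{99}

\bibitem{BK} A.~K.~Bousfield and D.~M.~Kan, {\it Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{CP} G.~Corti\~nas and N.~C.~Phillips, Algebraic $K$-theory and properly infinite $C^*$-algebras, arXiv:1402.3197.

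\bibitem{Cuntz} J.~Cuntz, A new look at $KK$-theory, {\it $K$-Theory} 1 (1987), 31--51.

\bibitem{HM} P.~de la Harpe and D.~McDuff, Acyclic groups of automorphisms, {\it Comment. Math. Helv.} 58 (1983), 48--71.

\bibitem{HS} P.~de la Harpe and G.~Skandalis, Produits finis de commutateurs dans les $C^*$-alg\`ebres, {\it Ann. Inst. Fourier} 34 (1984), no.~4, 169--202.

\bibitem{Higson} N.~Higson, Algebraic $K$-theory of stable $C^*$-algebras, {\it Adv. Math.} 67 (1988), 1--140.

\bibitem{Karoubi} M.~Karoubi, $K$-th\'eorie alg\'ebrique de certaines alg\`ebres d'op\'erateurs, in {\it Alg\`ebres d'op\'erateurs}, Lecture Notes in Math. 725, Springer, 1979, 254--290.

\bibitem{KW} M.~Karoubi and M.~Wodzicki, Algebraic and Hermitian $K$-theory of $\mathcal K$-rings, {\it Q. J. Math.} 64 (2013), 903--940.

\bibitem{Kuiper} N.~H.~Kuiper, The homotopy type of the unitary group of Hilbert space, {\it Topology} 3 (1965), 19--30.

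\bibitem{Milnor} J.~Milnor, On the homology of Lie groups made discrete, {\it Comment. Math. Helv.} 58 (1983), 72--85.

\bibitem{Palais} R.~S.~Palais, On the homotopy type of certain groups of operators, {\it Topology} 3 (1965), 271--279.

\bibitem{Sah} C.-H.~Sah, Homology of classical Lie groups made discrete, I. Stability theorems and Schur multipliers, {\it Comment. Math. Helv.} 61 (1986), 308--347.

\bibitem{SW} A.~A.~Suslin and M.~Wodzicki, Excision in algebraic $K$-theory, {\it Ann. of Math.} 136 (1992), 51--122.

\end{thebibliography}

\end{document}
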